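\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\newcommand{\XX}{\mathfrak{X}^r(M)}
\newcommand{\V}{\mathcal{V}}
\newcommand{\DOM}{\mathrm{DOM}}
\newcommand{\ov}{\overline}
\newcommand{\no}{\noindent}

\begin{document}

\title{\bf $C^r$-closing for flows on surfaces without arithmetic conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X$ be a $C^r$ vector field, $2\le r\le\infty$, on a compact surface $M$,
and let $p$ be a nontrivial recurrent point. We close the trajectory of $p$ by
an arbitrarily $C^r$-small perturbation in two situations, with no condition on
the associated interval exchange transformation.

In the first, $M$ is orientable and the trajectories that accumulate on $p$ in
the future (or those that do so in the past) are dense near $p$. The singular
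set is arbitrary, and all transitive flows are included. In the second, the
singularities in the closure of the trajectory of $p$ are hyperbolic saddles
near which $X$ preserves area. Here $M$ may be non-orientable, provided that no
closed chain of saddle connections in that closure reverses orientation.
\end{abstract}

\section{Introduction}

The $C^r$-closing problem asks whether a regular nonwandering point of a vector
field can be made periodic by an arbitrarily small perturbation in the $C^r$
topology. C.~Pugh [Pug] gave a positive answer for $r=1$. For $r\ge2$ the
problem is open, even for recurrent points of flows on surfaces; see the survey
[An-Z]. (The preprint [Gao] announces a general solution. We know of no
confirmation of it and do not use it.)

C.~Gutierrez [Gu3], extending his work on the torus [Gu1], proved $C^r$-closing
at a nontrivial recurrent point under three assumptions: the surface is
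orientable, the singularities are finite in number, and the return map is
semi-conjugate to an interval exchange transformation in a certain full measure
set. The last assumption is arithmetic. It excludes, for instance, the
rotations of bounded type. Aranson, Malkin and Zhuzhoma [A-M-Z] use a
condition of the same nature. Without it, localized perturbations [Gu2] and
twist perturbations [Car] can fail to close.

Two later results avoid the arithmetic assumption, both for hyperbolic
singularities. Gutierrez and Pires [G-P] obtained closing on any surface when
the return map is an infinitesimal contraction. S.~Lloyd [Llo] obtained it on
the torus when the cells attached to the recurrent set all point in the same
time direction. By a Denjoy-type theorem he deduced closing on the torus, for
$r\ge4$, when the divergence vanishes at the saddles. This deduction is not
available in higher genus, where even affine interval exchanges can have
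wandering intervals [C-G].

We remove the arithmetic assumption of [Gu3], in every genus, for two classes
of vector fields. For the first class we also remove the finiteness of the
singular set, and for the second we admit non-orientable surfaces. The two
results of Lloyd are the closest predecessors of ours. Basic definitions can be
found in [P-M].

\section{Statement of the results}

In what follows $M$ is a smooth compact connected surface without boundary,
$\chi$ is its Euler characteristic, and $\XX$ is the space of $C^r$ vector
fields on $M$ with the $C^r$ topology. For $X\in\XX$ we write $X_t$ for the
flow, $\gamma_p$ for the trajectory of $p$, and $\Omega(X)$ for the
nonwandering set. Closed trajectories are nonconstant. A regular point $p$ is
{\it nontrivial recurrent} if $\gamma_p$ is not closed and
$p\in\omega(p)\cup\alpha(p)$. The set $\ov{\gamma_p}$ is then called
{\it quasiminimal}. We say that $X$ is {\it closable at $p$} if every
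neighborhood of $X$ in $\XX$ contains a vector field with a closed trajectory
through $p$. Put
$$W^+(p)=\{x: p\in\omega(x)\},\qquad W^-(p)=\{x: p\in\alpha(x)\}.$$

\begin{teo}\label{A}
Let $M$ be orientable and let $X\in\XX$, $1\le r\le\infty$.
\begin{enumerate}
\item[(i)] If $p$ is nontrivial recurrent and one of the sets $W^+(p)$,
$W^-(p)$ is dense in a neighborhood of $p$, then $X$ is closable at every point
of $\ov{\gamma_p}$.
\item[(ii)] $X$ is closable at every point of the closure of the interior of
$\Omega(X)$.
\end{enumerate}
\end{teo}

The singularities may be degenerate and infinite in number. In particular, on
an orientable surface the $C^r$-closing lemma holds for every transitive vector
field, and at every locally dense trajectory.

We call a singularity of $X\in\XX$ a {\it conservative saddle} if it is a
hyperbolic saddle and $X$ preserves a $C^r$ area form in some neighborhood of
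it. A {\it closed chain} is a closed curve that runs through finitely many
saddle connections in the direction of the flow. It is {\it one-sided} if it
reverses orientation, which cannot happen when $M$ is orientable.

\begin{teo}\label{B}
Let $M$ be orientable or not, and let $\Lambda$ be a quasiminimal set of
$X\in\XX$, $2\le r\le\infty$. Suppose that every singularity in $\Lambda$ is a
conservative saddle and that $\Lambda$ contains no one-sided closed chain. Then
$X$ is closable at every point of $\Lambda$.
\end{teo}

Area need only be preserved in arbitrarily small neighborhoods of these
saddles. Nothing is assumed about the other singularities, or about the
attractors and repellors whose basins accumulate on $\Lambda$. We draw two
consequences.

\begin{teo}\label{C}
Let $X\in\XX$, $2\le r\le\infty$, have only hyperbolic singularities. If all
its saddles are conservative and it has no one-sided closed chain, then $X$ is
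closable at every regular nonwandering point.
\end{teo}

\begin{teo}\label{D}
Let $X\in\XX$, $2\le r\le\infty$, have only hyperbolic singularities. If all
its saddles are conservative, then $X$ is a $C^r$ limit of Morse--Smale vector
fields. For $r=2$ it suffices that the divergence vanish at each saddle.
\end{teo}

For orientable $M$, Theorem \ref{D} is contained in Peixoto's density theorem
[Pei]. Its content lies in the non-orientable case, where $C^r$ density is open
in general.

We do not solve the whole problem on surfaces, and our theorems enlarge the
class covered by [Gu3] without replacing its criterion. On an orientable
surface with finitely many singularities, a nontrivial recurrent point $p$ can
now fail to be closable only if three things happen together: its interval
exchange lies outside the full measure set of [Gu3], neither $W^+(p)$ nor
$W^-(p)$ is dense near $p$, and $\ov{\gamma_p}$ contains a singularity that is
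not a conservative saddle.

\section{Proof of the results}

We begin with a standard remark, used also in [Gu3]. Suppose that $Y_n\to X$
and that $Y_n$ has a closed trajectory through $p_n\to p$. Take diffeomorphisms
$F_n$ tending to the identity in the $C^\infty$ topology with $F_n(p_n)=p$.
The fields $(F_n)_*Y_n$ show that $X$ is closable at $p$. Thus it is enough to
produce closed trajectories arbitrarily near $p$, and {\it the set of points at
which $X$ is closable is closed}.

Let $\Sigma$ be a smooth transversal circle, or an open interval whose closure
is a smooth transversal segment. Let $P$ be the first return map to $\Sigma$,
with open domain $\DOM(P)$. Given an open interval $I$ whose closure is a
segment of $\Sigma$, take a thin flow box
$B=\{X_t(x):x\in I,\ -\eta<t<0\}$. Let $Z$ be a smooth vector field that
vanishes outside $B$ and, in $B$, is transversal to $X$ and points towards
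increasing $x$. For small $|t|$ we call $X+tZ$ a {\it push on $I$}. Its return
map is $\tau_t\circ P$, with the same domain as $P$. Here $\tau_t$ is an
increasing homeomorphism of $\Sigma$, continuous in $t$ and equal to the
identity outside $I$. For $x\in I$, the difference $\tau_t(x)-x$ has the sign
of $t$.

Let $G$ be the closure of the graph of $P$ in $\Sigma\times\Sigma$. A
{\it cycle of $G$} is a sequence $z_0,\dots,z_k=z_0$, $k\ge1$, with
$(z_i,z_{i+1})\in G$ for all $i<k$.

\begin{lem}\label{cycle}
If $z_0$ belongs to a cycle of $G$, then $X$ is closable at $z_0$.
\end{lem}

\no{\bf Proof:} After deleting loops we may assume that $z_0,\dots,z_{k-1}$
are distinct. Surround them by intervals with disjoint closures and consider
pushes on these intervals. Fix a small $\epsilon>0$. Since
$\tau_{-\epsilon}(z_i)<z_i<\tau_\epsilon(z_i)$, any point close enough to $z_i$
is sent to any other such point by some $\tau_t$ with $|t|\le\epsilon$. Choose
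$x_i\in\DOM(P)$ with $(x_i,P(x_i))$ close to $(z_i,z_{i+1})$, and push $P(x_i)$
to $x_{i+1}$, indices being taken modulo $k$. \qed

\begin{lem}\label{mono}
Let $C$ be a transversal circle whose return map $P$ preserves orientation. Fix
$o\in C$ and identify $C\setminus\{o\}$ with $(0,1)$. There is a finite set
$D\ni o$ such that, for each component $I$ of $C\setminus D$, the restriction
of $P$ to $I\cap\DOM(P)$ is an increasing map into $(0,1)$.
\end{lem}

\no{\bf Proof:} Call $[x,y]\subset(0,1)$ a {\it descent} if $x,y\in\DOM(P)$ and
$P(x)>P(y)$ in $(0,1)$. Take $m\ge1$ pairwise disjoint descents and let $E$ be
the set of their $n=2m$ endpoints. Let $R$ be a regular neighborhood of the
union of $C$ and the $n$ arcs of trajectory from $x\in E$ to $P(x)$. Its Euler
characteristic is $-n$. If $R$ has $b$ boundary circles, then $\chi\le b-n$.

The set $E$ cuts the side of $C$ from which trajectories leave into $n$
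intervals. Each boundary circle of $R$ runs along at least one of them, and
each interval is used once. Hence at most $2(n-b)\le-2\chi$ intervals share
their boundary circle with another interval. If $[x,y]$ does not share its
circle, then $P(y)$ immediately follows $P(x)$ in the cyclic order of $P(E)$.
At most one descent has this property. Therefore $m\le1-2\chi$.

A family of compact intervals with boundedly many pairwise disjoint members is
met by a finite set. (Take the infimum of the right endpoints, discard the
intervals that contain it, and repeat.) Let $D$ consist of such a set for the
descents, of $o$, and of $P^{-1}(o)$ if it exists. \qed

\medskip

The next proof makes connections one at a time, as in Peixoto's argument
[Pei]. We apply that idea to a continuous extension of $P^{-1}$, so that no
information about the singularities is needed.

\begin{prop}\label{dense}
Let $X\in\XX$, $1\le r\le\infty$, and let $C$ be a transversal circle whose
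return map $P$ preserves orientation and has dense domain. Then there are
vector fields arbitrarily close to $X$ with a closed trajectory meeting $C$.
\end{prop}

\no{\bf Proof:} By Lemma \ref{cycle}, it suffices to obtain a cycle of $G$
after finitely many arbitrarily small pushes.

{\it The inverse map.} Let $D$ and $D'$ be the sets given by Lemma \ref{mono}
for $X$ and $-X$. For a component $I$ of $C\setminus D$, let $K_I\subset(0,1)$
be the convex hull of $P(I\cap\DOM(P))$. It is an open interval. The formula
$$Q(y)=\sup\{x\in I\cap\DOM(P):P(x)<y\}$$
defines a nondecreasing map $K_I\to I$ with $Q(P(x))=x$ for
$x\in I\cap\DOM(P)$. This map is continuous, because its image is dense in $I$.

Add to $D$ the points $Q(y)$ with $y\in D'\cap K_I$, for every $I$. The
intervals $K_I$ of the new partition miss $D'$. They are then pairwise
disjoint: two that met would lie in one component of $C\setminus D'$, where
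$P^{-1}$ is increasing, and this forces one to lie to the left of the other.
So $Q$ is well defined on $U=\bigcup K_I$, and it is continuous and
nondecreasing on each component. The density of $\DOM(P)$ gives:
\begin{enumerate}
\item[(a)] If $y<y'$ lie in one component of $U$ and $Q(y)<Q(y')$, there is
$x\in\DOM(P)$ with $Q(y)<x<Q(y')$ and $y<P(x)<y'$.
\end{enumerate}

Let $F\subset C$ be a finite set containing $D$ and the endpoints of all the
$K_I$. Call $y\in F$ {\it bad} if $y\in U$ and $Q(y)\notin F$. A push on an
interval of $C\setminus F$ replaces $Q$ by $Q\circ\tau_t^{-1}$. It changes
neither $D$, nor $U$, nor the values of $Q$ on $F$, and it preserves the
properties above.

{\it Removing a bad point.} We claim that, if there is a bad point $y_0$, then
either $G$ has a cycle, or the number of bad points can be lowered by an
arbitrarily small push and an enlargement of $F$.

Put $y_k=Q^k(y_0)$. If at some time $k\ge1$ this orbit meets $F$, leaves $U$
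or repeats a point, we add $y_1,\dots,y_k$ to $F$, for the first such $k$, and
the claim holds. Assume therefore that the $y_k$, $k\ge1$, are distinct points
of $U\setminus F$. Let $A_k\subset U$ be the component of $C\setminus F$ that
contains $y_k$.

If $y_{k_i}\to z$ and $y_{k_i+1}\to z'$, then $(z',z)\in G$ by (a). Hence $G$
has a cycle if $(y_k)$ has only finitely many accumulation points. Assume that
it has infinitely many. One of them, $z$, lies outside $F$. Moreover $(A_k)$
is not eventually periodic, since a period $q$ would make every sequence
$(y_{k+iq})_i$ eventually monotone.

Consider pushes on a small interval around $z$. Fix a small $\epsilon>0$ and,
for $0\le t\le\epsilon$, put
$$\theta_t=\tau_{-t}^{-1},\qquad y_k(t)=(Q\circ\theta_t)^k(y_0).$$
If $y_k(t)\in F$ for some $t$ and some $k\ge1$, we make that push and enlarge
$F$ as before. Suppose that this never happens. By induction on $k$, the point
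$y_k(t)$ is defined, depends continuously on $t$, stays in $A_k$ and satisfies
$y_k(t)\ge y_k$.

Since $\theta_\epsilon(z)>z$, there are $m\ne n$ with $A_m=A_n$ and
$y_n<y_m<\theta_\epsilon(y_n)$. Let $j\ge1$ be the least integer with
$A_{m+j}\ne A_{n+j}$. Monotonicity gives, successively for $i=1,\dots,j$,
$$y_{n+i}\le y_{m+i}\le y_{n+i}(\epsilon).$$
For $i=j$ the outer terms lie in the interval $A_{n+j}$ and the middle term
does not. This contradiction proves the claim.

{\it Conclusion.} We may now assume that there are no bad points. Let
$A=(a,b)$ be a component of $C\setminus F$. No $y\in F$ lies in the convex hull
of $P(A\cap\DOM(P))$, for then $Q(y)\in A$ and $y$ would be bad. So
$P(A\cap\DOM(P))$ lies in a single component $A'$ of $C\setminus F$. Define
$f_A:\ov A\to\ov{A'}$, with closures taken in $[0,1]$, as the right-hand limit
of $P$ at the points of $[a,b)$ and its left-hand limit at $b$. This map is
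nondecreasing and its graph lies in $G$.

The map $A\mapsto A'$ has a periodic component. Composing the $f_A$ along its
orbit gives a nondecreasing map of a compact interval into itself. Such a map
$f$ has a fixed point, namely $\sup\{x:f(x)\ge x\}$, and the fixed point yields
a cycle of $G$. \qed

\begin{prop}\label{local}
Let $M$ be orientable or not, and let $p$ be a nontrivial recurrent point of
$X\in\XX$. Suppose that the return map to some open transversal interval
through $p$ preserves orientation. If $W^+(p)$ is dense near $p$, or if $p$ is
interior to $\Omega(X)$, then $X$ is closable at $p$.
\end{prop}

\no{\bf Proof:} Let $V$ be a small open neighborhood of $p$, and let
$\Sigma\subset V$ be such an interval. We recall the usual construction of a
transversal circle. Take $x\in\gamma_p\cap\DOM(P)$ with, say, $x<P(x)$. In the
flow box from $[x-\eta,x+\eta]$ to its image under $P$, draw a transversal
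diagonal from $x+\eta$ to $P(x-\eta)$. Return to $x+\eta$ along $\Sigma$ and
smooth the resulting curve. We get a transversal circle $C$ that meets
$\gamma_p$ and lies in the open set $O=\bigcup_tX_t(\Sigma)$. The flow preserves
a transverse orientation on $O$, so the return map to $C$ preserves
orientation.

This return map has dense domain. In the first case the invariant set $W^+(p)$
is dense in $C$, and its points return to $C$ because they accumulate on
$\gamma_p$. In the second case all points of $C$ are nonwandering. So
Proposition \ref{dense} applies. By compactness of $C$, if $Y$ is close enough
to $X$, every trajectory of $Y$ that meets $C$ also meets $V$. \qed

\medskip

\no{\bf Proof of Theorem \ref{A}:} All return maps preserve orientation. The
hypothesis of (i) holds at every point of $\gamma_p$, so (i) follows from
Proposition \ref{local}, applied to $X$ or to $-X$. By Baire's theorem,
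recurrent points are dense in the interior of $\Omega(X)$. The regular ones are
periodic or are covered by Proposition \ref{local}. On an open set of
singularities, a small rotational field creates closed trajectories. Thus $X$
is closable on a dense subset of the interior of $\Omega(X)$, which gives (ii).
\qed

\medskip

We turn to Theorem \ref{B}, and assume its hypotheses until it is proved. Write
$\Lambda=\ov{\gamma_p}$ with $p$ nontrivial recurrent, and fix neighborhoods $V$
of $p$ and $\V$ of $X$. We use the following consequence of Maier's theorems
[A-B-Z, Chapter 2]. It passes to non-orientable surfaces by lifting to the
orientable double cover.
\begin{enumerate}
\item[(b)] If the limit set of a half-trajectory contained in $\Lambda$ has a
regular point, then this limit set is $\Lambda$.
\end{enumerate}
Thus $\Lambda$ contains no closed trajectory, and each of its half-trajectories
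is dense in $\Lambda$ or tends to one of its finitely many saddles.

Near a saddle $\sigma\in\Lambda$, let $\nu$ be the invariant area form. Then
$\nu(X,\cdot)=dH$ for a $C^{r+1}$ first integral $H$ with $H(\sigma)=0$. We call
the value of $H$ the {\it level}. Choose a small compact neighborhood
$N_\sigma$ of $\sigma$ bounded by four arcs of trajectory and four smooth
transversal segments, two {\it entrances} and two {\it exits}. The level is a
coordinate on each of these segments, with range $[-c,c]$. A trajectory that
enters at level $h\ne0$ leaves at level $h$. For a given entrance, the two signs
of $h$ lead to the two different exits.

We take the $N_\sigma$ pairwise disjoint, and disjoint from a compact
transversal segment $\Sigma\subset V$ that has $p$ in its interior. Let $S$ be
the union of $\Sigma$ and all entrances and exits. Each of these segments is
regarded as part of a slightly longer transversal, that of $\Sigma$ being
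contained in $V$.

The perturbation we use changes the level of a saddle and preserves the level
of every trajectory that passes it. It is a local form of the familiar
variation of relative periods of a closed one-form. Let $\beta_\sigma$ be a
smooth function, equal to $1$ near $\sigma$ and supported in the interior of
$N_\sigma$. Define $X^s$ near $N_\sigma$ by
$\nu(X^s,\cdot)=d(H+s\beta_\sigma)$, and put $X^s=X$ elsewhere. Then $X^s\to X$
in $\XX$ as $s\to0$.

\begin{lem}\label{move}
If $|s|$ is small, a trajectory of $X^s$ that starts on a (prolonged) entrance
of $N_\sigma$ at level $h\ne s$ reaches an exit at the same level $h$. This exit
is the one that $X$ uses, from that entrance, for levels of the sign of $h-s$.
\end{lem}

\no{\bf Proof:} The first integral $H+s\beta_\sigma$ equals $H$ on the
entrances and exits, so we only have to identify the exit. Take a smaller
neighborhood $N'$ of the same shape as $N_\sigma$, on which $\beta_\sigma=1$ and
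$X^s=X$. The four local separatrices cross $N_\sigma\setminus N'$ in finite
time. Hence there is $h_0>0$ such that, for $|h|,|s|<h_0$, the trajectory follows
the incoming separatrix up to $N'$, crosses $N'$ along $H=h-s$, and follows the
corresponding outgoing separatrix. For $|h|\ge h_0$ the crossing times under $X$
are bounded, and the statement holds for small $s$ by continuity. \qed

\medskip

For $x\in\Lambda\cap S$, let $T(x)$ be the next point of $S$ on the trajectory
of $x$. By (b), it is defined except at the points of level $0$ of the
entrances. To each $x$ in the domain of $T$ we attach a local map $g_x$, with
$g_x(x)=T(x)$, as follows.
\begin{enumerate}
\item[(c1)] If $x$ lies on an entrance, $g_x$ is the level-preserving map from
that entrance to the exit containing $T(x)$. It is defined on {\it both} sides
of level $0$, although it follows the flow on one side only.
\item[(c2)] Otherwise, $g_x$ is the holonomy along the arc of trajectory from
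$x$ to $T(x)$.
\end{enumerate}
The arcs in (c2) miss the interiors of the $N_\sigma$. Their durations are
bounded. Indeed, by (b), each trajectory in $\Lambda$ will cross the interior
of $\Sigma$ or enter the interior of some $N_\sigma$, and this is an open
condition on a compact set of initial points. Since $r\ge2$, there are
therefore $\delta>0$ and $\kappa>1$ such that every $g_x$ is defined on
$[x-\delta,x+\delta]$ and satisfies there
$$|g_x'|\le\kappa,\qquad \big|(\log|g_x'|)'\big|\le\kappa .$$
We take $\delta$ so small that, in case (c2), the arcs of trajectory defining
$g_x$ on this interval miss the supports of all the $\beta_\sigma$.

A {\it string} is a sequence $x_0,\dots,x_n$ in $\Lambda\cap S$ with
$x_{i+1}=T(x_i)$.

\begin{lem}\label{visit}
Let $\Sigma'\subset\Sigma$ be an open interval containing $p$.
\begin{enumerate}
\item[(d1)] There is $L$ such that every string with more than $L$ points meets
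$\Sigma'$.
\item[(d2)] A string meets $\Sigma'$ if it starts and ends on entrances of the
same $N_\sigma$, at sufficiently small levels of opposite signs.
\end{enumerate}
\end{lem}

\no{\bf Proof:} Consider strings $x^k_0,\dots,x^k_{n_k}$ that miss $\Sigma'$.
Pass to a subsequence along which $n_k$ is constant or tends to infinity, and
each $x_i^k$ converges to a point $z_i\in\Lambda\cap S$. For each $i$, either an
arc of trajectory missing $\Sigma'$ joins $z_i$ to $z_{i+1}$, or these are the
points of level $0$ of an entrance and an exit of one $N_\sigma$. By (b), a
half-trajectory of $\Lambda$ that misses $\Sigma'$ tends to a saddle.

Suppose that (d1) fails, so that we may take $n_k\to\infty$. Then infinitely
many $z_i$ are points of level $0$ of entrances. For these $i$ we have
$x_i^k\ne z_i$, and we may assume that $x_i^k$ tends to $z_i$ from one side.
Choose two such indices $i<j$ with $z_i=z_j$ and the same side. The limit curve
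between them is a closed chain that does not contain $p$. The holonomy $f$
along it is an increasing map between half-neighborhoods of $z_i$ on that side,
and the arcs defining it stay away from $p$. For large $k$, one of the maps $f$,
$f^{-1}$ sends the interval between $z_i$ and $x^k_i$ into itself. The
corresponding half-trajectory of $x_i^k$ crosses the entrance infinitely often
and stays away from $p$. This contradicts (b).

Suppose that (d2) fails. By (d1) we may take $n_k$ constant, and the limit curve
is then a closed chain from $\sigma$ to $\sigma$. For large $k$ the trajectory of
$x^k_0$ runs along this chain without crossing it. Orient $N_\sigma$ by $\nu$.
Since $dH=\nu(X,\cdot)$, positive levels lie to the left of all four oriented
separatrices. So the trajectory starts on one side of the chain and comes back
on the other. The chain is one-sided, contrary to the hypothesis. \qed

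\medskip

Given a string $x_0,\dots,x_n$ and a point $u$ near $x_0$, write
$$\varphi_i=g_{x_{i-1}}\circ\cdots\circ g_{x_0},\qquad u_i=\varphi_i(u).$$
An interval $I\ni x_0$ is {\it $\epsilon$-thin} along the string if $u_i$ is
defined and $|u_i-x_i|\le\epsilon$ for all $u\in I$ and $0\le i\le n$. The points
$u_i$ need not lie on one trajectory of $X$, since they may pass saddles on the
wrong side. The next proposition repairs this. As in Pugh's proof [Pug], we may
have to settle for a part of the string.

\begin{prop}\label{thin}
There is $\epsilon\in(0,\delta)$ with the following property. Suppose that $I$
is $\epsilon$-thin along a string $x_0,\dots,x_n$, $n\ge1$, which meets $\Sigma$,
and that $\varphi_n$ has a fixed point $u\in I$. Then some $Y\in\V$ has a closed
trajectory meeting $V$.
\end{prop}

\no{\bf Proof:} The field $Y$ will equal $X^{s_\sigma}$ in each $N_\sigma$ and
$X$ elsewhere. Choose $\epsilon$ so that $Y\in\V$ and Lemma \ref{move} applies
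whenever all $|s_\sigma|\le2\epsilon$. We also require (d2) to hold, with
$\Sigma'$ the interior of $\Sigma$, for levels of modulus at most $2\epsilon$.

Call an index $i<n$ a {\it passage at $\sigma$} if $x_i$ lies on an entrance of
$N_\sigma$. Call it positive or negative according to the level of $x_i$. For
$v\in I$, let $h_i(v)$ be the level of $v_i$. A positive and a negative passage
at the same saddle {\it collide at $v$} if their levels $h_i(v)$ are equal. They
need not use the same entrance.

By thinness, negative passages always have $h_i(v)<\epsilon$ and positive ones
have $h_i(v)>-\epsilon$. Consider a set of passages at $\sigma$ in which each
negative one has smaller level $h_i(v)$ than each positive one. Then some
$s_\sigma\in[-\epsilon,\epsilon]$ lies strictly above the former levels and
strictly below the latter. By Lemma \ref{move}, with such a separating value the
flow of $Y$ takes $v_i$ to $v_{i+1}$ for all passages in the set. For indices
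that are not passages it does so automatically.

Move $v$ from $x_0$ to $u$. If no collision occurs, then at $v=u$ we can separate
all the passages, at every saddle. The points $u_0,\dots,u_n=u_0$ then lie on a
closed trajectory of $Y$, which meets $V$.

Otherwise stop at the first $v$ at which a collision occurs. At each saddle, the
levels of the negative passages are still at most those of the positive ones.
Among the colliding pairs $i<j$, choose one with $j-i$ minimal. Let $\sigma$ be
its saddle and $h$ its common level. The levels of $x_i$ and $x_j$ have opposite
signs and lie within $\epsilon$ of $h$. So $|h|\le\epsilon$, and these two
levels have modulus at most $2\epsilon$. By (d2), the string $x_i,\dots,x_j$
meets $\Sigma$.

Consider the passages strictly between $i$ and $j$. By minimality no two of them
collide, so they can be separated at each saddle other than $\sigma$. At
$\sigma$ none of them has level $h$, for it would collide with $i$ or with $j$.
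Thus the negative ones lie strictly below $h$ and the positive ones strictly
above, and every $s_\sigma$ close enough to $h$ separates them. Choose
$s_\sigma\ne h$ on the side of $h$ for which the trajectory of $v_j$ leaves
through the exit containing $x_{i+1}$. It leaves at level $h$, that is, at the
point $v_{i+1}$. Hence $v_{i+1},\dots,v_j$ lie on a closed trajectory of $Y$,
which meets $V$. \qed

\medskip

\no{\bf Proof of Theorem \ref{B}:} Since $p$ may be any point of $\gamma_p$, it
is enough to find $Y\in\V$ with a closed trajectory meeting $V$. The hypotheses
and the constructions above are symmetric under reversal of time.

{\it Case 1: $\Lambda$ is nowhere dense.} We find the fixed point by the
argument of Schwartz [Sch] and Sacksteder [Sac], applied to the maps $g_x$.
Choose the segments of $S$ with endpoints outside $\Lambda$. A {\it gap} is a
component of $S\setminus\Lambda$ with both endpoints in $\Lambda$. There are
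infinitely many gaps.

For all but finitely many gaps $J=(x,y)$, the interval $g_x(J)$ is a gap with
endpoints $T(x)$ and $T(y)$. On an entrance this holds when $\ov J$ misses level
$0$. On the other segments it holds when $J$ is short, by compactness, because
the first return map to $S$ equals $g_x$ near each $x\in\Lambda$. We obtain an
injective map defined on all gaps but finitely many. It has no periodic gap,
since $\Lambda$ has no closed trajectory. So some gap has an infinite forward or
backward orbit.

Reversing time if necessary, we get distinct gaps $J_0,J_1,\dots$, shorter than
$\delta$, with endpoints $x_i$ such that $x_{i+1}=T(x_i)$ and
$J_{i+1}=g_{x_i}(J_i)$. Put $a_n=|\varphi_n'(x_0)|$, and let $|S|$ be the total
length of $S$. From $\sum|J_i|\le|S|$ we obtain
$$a_n\le e^{\kappa|S|}\,|J_n|/|J_0|,\qquad\hbox{so}\qquad
A=\sum_{n\ge0}a_n<\infty .$$
Choose $\eta>0$ with $2\eta A\le\min\{\epsilon,(\log2)/\kappa\}$, and let
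$I=[x_0-\eta,x_0+\eta]$. Then $|\varphi_n'|\le2a_n$ on $I$ for every $n$. Indeed,
if this holds for all $i<n$, then $|u_i-x_i|\le2\eta a_i\le\epsilon$ for
$u\in I$. So $\varphi_n$ is defined on $I$, and
$$\log\frac{|\varphi_n'(u)|}{a_n}\le\kappa\sum_{i<n}2\eta a_i\le\log2 .$$
In particular $I$ is $\epsilon$-thin along $x_0,\dots,x_n$ for every $n$. By (b),
$\omega(x_0)=\Lambda$. Hence there is $n$ such that the string meets $\Sigma$,
$|x_n-x_0|<\eta/2$ and $a_n<1/4$. Then $\varphi_n(I)\subset I$, so $\varphi_n$
has a fixed point and Proposition \ref{thin} applies.

{\it Case 2: $\Lambda$ has interior points.} The interior of $\Lambda$ is
invariant and meets $\gamma_p$, so it contains $p$. It is contained in
$\Omega(X)$. We may assume that $\omega(p)=\Lambda$ and $\Sigma\subset\Lambda$.
If the return map to some transversal interval through $p$ preserves
orientation, Proposition \ref{local} applies. Assume that there is no such
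interval.

Put $x_i=T^i(p)$. Call a point $x_i\in\Sigma$ {\it direct} or {\it reversed}
according as $\varphi_i'(p)$ is positive or negative. There are reversed points
arbitrarily near $p$. Otherwise the return map to a small interval around $p$
would preserve orientation on a dense set, and hence on its whole domain.
Following such points along the arc from $p$ to $x_i$, we find points of the
opposite kind near each $x_i$ interior to $\Sigma$. So both kinds are dense in
$\Sigma$.

Take an open interval $\Sigma'\ni p$ whose closure is interior to $\Sigma$, and
let $L$ be given by (d1). Let $\rho>0$ be smaller than $\epsilon\kappa^{-L}$ and
than the distance from $\Sigma'$ to the ends of $\Sigma$. Fix $n$ such that
every open interval of length $\rho$ in $\Sigma$ contains points $x_i$, $i\le n$,
of both kinds.

Let $u$ increase from $p$, and consider the points $u_i$ with $i\le n$ and
$x_i\in\Sigma$. The direct ones move to the right and the reversed ones to the
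left. Until two of them meet, they keep their order. If $x_i\in\Sigma'$, a point
of the opposite kind starts less than $\rho$ ahead of $u_i$ and moves towards
it, so $|u_i-x_i|<\rho$. Every index is at most $L$ steps after an index of this
sort. Therefore $|u_i-x_i|\le\kappa^L\rho<\epsilon$ for all $i\le n$, and the
$u_i$ remain defined.

As $u=u_0$ itself cannot move further than $\rho$, there is a first $u$ at which
two of these points meet, say $u_i=u_j$ with $i<j$. The interval between $x_i$
and $u_i$ is $\epsilon$-thin along $x_i,\dots,x_j$, and $u_i$ is a fixed point for
this string. Proposition \ref{thin} applies again. \qed

\medskip

\no{\bf Proof of Theorem \ref{C}:} When the singularities are hyperbolic, every
$\alpha$- or $\omega$-limit set is a singularity, a closed trajectory, a finite
union of saddles and saddle connections, or a quasiminimal set
[N-Z, Theorem 2.6.1]. It follows that
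\begin{enumerate}
\item[(e1)] $X$ is closable at every regular point $z$ of a limit set.
\end{enumerate}
For a quasiminimal set this is Theorem \ref{B}. For a union of connections, the
successive crossings of a small transversal through $z$ converge to $z$, and
Lemma \ref{cycle} applies.

Let $p$ be a regular point at which $X$ is not closable. We show that $p$ is
wandering. Take an open transversal interval $\Sigma\ni p$ such that $X$ is
closable at no point of $\ov\Sigma$, and let $P$ be its return map. Let $\Sigma_1$
be a compact transversal segment that either misses $\ov\Sigma$ or contains it
in its interior. Then:
\begin{enumerate}
\item[(e2)] As $x$ ranges over a component of $\DOM(P)$, the arc from $x$ to
$P(x)$ crosses $\Sigma_1$ a bounded number of times.
\end{enumerate}
Indeed, this number is locally constant except at the finitely many $x$ whose
arc contains an endpoint of $\Sigma_1$.

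Let $x\in\Sigma$ be an endpoint of a component of $\DOM(P)$, and suppose that its
forward trajectory does not hit an end of $\Sigma$. By (e1), $\omega(x)$ misses
$\ov\Sigma$, and then by (e2) it has no regular point. It is not a sink, since
points near $x$ return. So $x$ is the last point of $\Sigma$ on a stable
separatrix. Consequently $\DOM(P)$ has finitely many components.

Let $x$ tend to $q_0=p$ from one side. For each $k$, either $P^k(x)$ is undefined
for all $x$ close enough to $p$, or it tends monotonically to a point
$q_k\in\ov\Sigma$. Suppose that $q_k=q_l$ with $k<l$. By (e2), the arcs from
$P^k(x)$ to $P^l(x)$ cross a prolongation of $\Sigma$ boundedly often. Pass to a
sequence along which the crossing points converge, and take a transversal
interval around $q_k$ whose closure contains no other limit. For this interval
$(q_k,q_k)\in G$, which Lemma \ref{cycle} forbids.

So the $q_k$ are distinct. If there were infinitely many, then for large $k$
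they would not be endpoints of components of $\DOM(P)$, and we would have
$q_{k+1}=P(q_k)$. This contradicts (e1). Thus on each side of $p$ there are
finitely many $q_k$, and $q_k\ne p$ for $k\ge1$. Hence $p$ is wandering. \qed

\medskip

\no{\bf Proof of Theorem \ref{D}:} Let $\V$ be an open neighborhood of $X$. Let
$\mathcal C$ be the set of smooth fields in $\V$ whose singularities are
hyperbolic and which preserve a smooth area form near each saddle. If the
saddles of $X$ are conservative, we see that $\mathcal C\ne\emptyset$ by
smoothing $\nu$ and $H$ near the saddles and $X$ elsewhere.

The same is true if $r=2$ and the divergence vanishes at the saddles. In
coordinates $z$ centered at a saddle, $\mathrm{div}\,X=\ell(z)+o(|z|)$ with
$\ell$ linear. Choose a linear function $w$ with $w(DX(0)z)=-\ell(z)$, and put
$\nu=e^w\,dz_1\wedge dz_2$. The divergence of $X$ with respect to $\nu$ is
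$o(|z|)$, so the $2$-jet of $\nu(X,\cdot)$ is $dH$ for a polynomial $H$. The field
$X'$ defined by $\nu(X',\cdot)=dH$ has the same $2$-jet as $X$. It can therefore
replace $X$ near the saddle by a $C^2$-small perturbation.

Choose $Y\in\mathcal C$ so that the subspace of $H_1(M;\mathbb R)$ spanned by its
hyperbolic closed trajectories has maximal dimension. Let
$\gamma_1,\dots,\gamma_d$ be such trajectories forming a basis. They persist
under small perturbations. Once the singularities are hyperbolic, the
perturbations in the Kupka--Smale theorem can be made outside a small
neighborhood of them [P-M, Chapter 3]. We may thus assume that all closed
trajectories of $Y$ are hyperbolic and that $Y$ has no saddle connection.

Suppose that $Y$ has a nontrivial recurrent trajectory. Construct a transversal
circle as in Proposition \ref{local}, on the orientable double cover if
necessary, and project it to $M$. We get an immersed closed transversal $C$ that
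meets this trajectory and misses the $\gamma_i$. It is co-oriented by $Y$, so
intersection with $C$ is a linear form on $H_1(M;\mathbb R)$ that vanishes on the
$\gamma_i$.

Theorem \ref{B} gives a nearby smooth field with a closed trajectory $\gamma$
meeting $C$. This field is in $\mathcal C$, because neither the pushes nor the
fields $X^s$ change anything near a singularity. A small perturbation near
$\gamma$ makes $\gamma$ hyperbolic. Its intersection number with $C$ is positive,
which contradicts the maximality of $d$.

So $Y$ is a Kupka--Smale field with only trivial recurrence. On a compact
surface such a field is Morse--Smale [P-M, Chapter 4, Section 2]. \qed

\end{document}
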